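# The Ahlswede–Han conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1983 Ahlswede and Han conjectured that compress-and-forward achieves the capacity of a channel whose i.i.d. state is described to the receiver over a rate-limited link. We disprove the conjecture in three ways. The ratio of the capacity to the conjectured value is unbounded, and so is their difference. For one channel with binary input, state and output, no finite-letter extension of the formula is correct. The same three conclusions follow for the Han–Kobayashi region of the interference channel, and for the Li–Simeone–Yener region of the multiple-access channel with strictly causal states. All proofs are analytic.

## 1. Introduction

All alphabets are finite and rates are in nats. We write $h$ for the binary entropy function and $\mathrm{KL}$ for relative entropy.

### 1.1 The conjecture

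A memoryless channel $P_{Y|XS}$ has an i.i.d. state $S^n$ that the encoder does not observe. A helper observes $S^n$ and sends the receiver an index taking at most $e^{nr}$ values. Let $C(r)$ be the capacity under the average error criterion. This is a primitive relay channel in which the relay's observation is independent of the input.

Define
$$A(r)=\sup\{\,I(X;Y|U,Q):\ I(S;U|Y,Q)\le r\,\},\tag{1}$$
where the supremum is over all laws $P_QP_{X|Q}P_SP_{U|SQ}P_{Y|XS}$.

Ahlswede and Han [1, Section V] conjectured that $C(r)$ equals (1) with $Q$ constant; see also [2, Section 8]. We allow time sharing and impose no cardinality bounds, which can only increase (1).

Let $A_k(r)$ be $1/k$ times the value of (1) for $k$ uses of the channel with helper rate $kr$. Thus $A_1=A$. Compress-and-forward [3, Theorem 6], with time sharing, gives
$$A_k(r)\le C(r)\qquad(k\ge1,\ r>0).\tag{2}$$
Inequality (2) and Shannon's channel coding theorem are the only coding theorems we use.

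### 1.2 Previous results

The conjecture was proved in several special cases:

- by Cover and Kim [2], when $S$ is a function of $(X,Y)$;
- by Aleksic, Razaghi and Yu [4], for a class of modulo-sum channels;
- by Tandon and Ulukus [5], for a two-state erasure channel.

Tandon and Ulukus also gave a general upper bound, which El Gamal, Gohari and Nair [6] improved. To our knowledge, no counterexample was known.

For interference channels, Nair, Xia and Yazdanpanah [7] found binary channels on which the two-letter Han–Kobayashi region [8] exceeds the one-letter region. Their gains in weighted sum rate are below two percent, and they noted that the better two-letter input in their worked example is a repetition code. For Gaussian interference channels, the Han–Kobayashi region is within one bit of capacity [9]. Marton's broadcast region was recently shown to be suboptimal as well [10].

For the multiple-access channel (MAC) with independent, strictly causal states, the inner bound of Li, Simeone and Yener [11] improves that of Lapidoth and Steinberg [12]. We know of no earlier example on which it is not tight.

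### 1.3 New results

**Theorem 1 (unbounded ratio).** For each integer $b\ge2$ there is a binary-input channel with $2b^3$ states and $2b^3$ outputs such that
$$A_k(r)\le\Big(1-\Big(\frac{b-1}{b+1}\Big)^k\Big)r\le\frac{2k}{b}\,r\qquad\text{for all }k\text{ and }r,$$
while
$$\Big(1-\frac{h(1/(2b))}{\ln2}\Big)r\le C(r)\le r\qquad\text{for }0\le r\le\frac{\ln 2}{b^4}.$$

Already $b=4$ gives $A(r)\le0.4\,r$ and $C(r)\ge0.45\,r$. As $b$ grows with $k$ fixed, the capacity approaches the cut-set bound $r$, while $A_k$ is a vanishing fraction of it.

**Theorem 2 (no finite-letter extension is correct).** Let $S$ be a fair bit and $X\in\{0,1\}$. Let $Y=S$ if $X=0$, and let $Y$ be an independent fair bit if $X=1$. For each fixed $k$, as $r\downarrow0$,
$$A_k(r)=r-(c_k+o(1))\frac{r}{\ln(1/r)},\qquad c_k=-2^k\ln(1-2^{-k}).$$
The sequence $c_k$ is strictly decreasing. Hence, for every $k$, we have $A_k(r)<A_{k+1}(r)\le C(r)$ for all sufficiently small $r>0$.

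**Theorem 3 (unbounded difference).** For each prime $q\ge5$ there is a channel with alphabets of size $O(q^6)$ such that, with $\ell=\ln q$,
$$C(\tfrac54\ell)\ge\tfrac65\ell,\qquad A(r)\le\tfrac25\ell+\tfrac35r+O(\ln\ell)\quad\text{for all }r.$$
The implied constants are absolute. In particular, $C(r)-A(r)\ge\ell/20-O(\ln\ell)$ at $r=5\ell/4$.

**Theorem 4 (networks).** Consider either two-user interference channels with the Han–Kobayashi bound, or two-user MACs with independent strictly causal states with the Li–Simeone–Yener bound. Let $\mathcal C$ be the capacity region and $\mathcal I_k$ the closed, normalized $k$-letter inner bound. In each model:

- **(a)** For every $k$ and $\varepsilon>0$, some channel has a pair $(R_1,R_2)\in\mathcal C$ with $(\varepsilon R_1,R_2)\notin\mathcal I_k$.
- **(b)** One fixed channel with binary inputs has $\mathcal I_k\ne\mathcal C$ for every $k$.
- **(c)** For every $\gamma>0$, some channel has a pair $(R_1,R_2)\in\mathcal C$ with $R_1,R_2>\gamma$ and $(R_1-\gamma,R_2-\gamma)\notin\mathcal I_1$.

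### 1.4 The idea

Our argument has a parallel in the work of Lapidoth and Ni [13]. They show that a state-dependent MAC becomes tractable if the receiver must also reconstruct the state. The state is binned, its bin index is forwarded, and the rates are charged for the reconstruction. For an input independent of the state, this charge is the last term in
$$I(X,S;Y)-H(S)=I(X;Y)-H(S|X,Y).$$

Formula (1) contains a reconstruction requirement of the same kind, because the receiver recovers a description $U$ of each state symbol. The corresponding charge is $I(S;U|X,Y,Q)$. Our upper bounds on $A_k$ are lower bounds on this charge.

Our codes repeat one layer of the input over a block and have the receiver reconstruct only a function of the whole block of states. The charge is then paid once per block. In Theorems 1 and 3 that function is the sum of the states, or a bin index of the sum. The use of sums goes back to Körner and Marton [14].

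## 2. Masked channels

Let $G$ be a finite abelian group and $K(t,o|x)$ a channel with $t\in G$. The associated *masked channel* has $S$ uniform on $G$ and output
$$Y=(S+T,\ O),$$
where $(T,O)$ is drawn from $K(\cdot,\cdot|X)$ independently of $S$. Its $k$-fold extension is the masked channel for $G^k$ and $K^{\otimes k}$. The side output $O$ is constant in Sections 3 and 4.

Let $p$ be an input law and $f$ a law on $G$. Take $X\sim p$, and take $D\sim f$ independent of $(X,T,O)$. Define the following functions of the pair $(p,f)$:
$$\begin{aligned}
g&=I(X;D+T,O),& g_0&=I(X;O),\\
\rho&=H(D+T|O)-H(D),& j&=H(D+T|X,O)-H(D).
\end{aligned}$$
Then $j\ge0$ and
$$\rho=g-g_0+j.\tag{3}$$
As the next lemma shows, $g$ is the message rate and $\rho$ is the helper rate. The term $j$ is the reconstruction charge.

**Lemma 5.** For a masked channel,
$$A(r)=\sup\{\mathbb Eg:\ \mathbb E\rho\le r\},$$
where the supremum is over finitely supported random pairs $(p,f)$. In particular, $A$ is concave, and hence continuous for $r>0$.

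*Proof.* Given a law in (1), let $p$ be the conditional law of $X$ given $Q$, and let $f$ be that of $S$ given $(Q,U)$. Given $Q$, the triple $(X,T,O)$ is independent of $(S,U)$. Therefore
$$I(X;Y|U,Q)=\mathbb Eg.\tag{4}$$
Given $Q$, the chain $U-S-Y$ is Markov, $O$ is independent of $U$, and $S+T$ is uniform and independent of $O$. Hence
$$\begin{aligned}I(S;U|Y,Q)&=I(S;U|Q)-I(Y;U|Q)\\&=H(S+T|O,U,Q)-H(S|U,Q)=\mathbb E\rho.\end{aligned}$$

Conversely, given a random pair $(p,f)$, let $Q$ index its values. Given $Q$, draw $X\sim p$ and $D\sim f$ independently of each other and of $S$, and set $U=S-D$. The law of $S$ given $(Q,U)$ is a translate of $f$. Translation changes neither $g$ nor $\rho$. ∎

## 3. Proof of Theorem 1

Put $\Delta=b^3$ and $G=\mathbb Z_{2\Delta}$. The input is $X\in\{0,1\}$, and $T\in\{0,1\}\subset G$ equals $X$ with probability $(1+1/b)/2$. The output is $Y=S+T \pmod{2\Delta}$.

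**Upper bound on $A_k$.** We use the standard Doeblin coupling. Work with the $k$-fold channel and fix $(p,f)$. Put $\delta=((b-1)/(b+1))^k$. Any two transition probabilities of $K^{\otimes k}$ have ratio at least $\delta$. Bayes' rule then gives $P(x|t)\ge\delta p(x)$, so
$$P(x|t)=\delta p(x)+(1-\delta)P'(x|t)$$
for some kernel $P'$.

We may therefore generate $(X,T,D)$ as follows. Draw $T$, $D$ and a bit $E$ independently, with $\Pr(E=0)=\delta$. If $E=0$, draw $X$ afresh from $p$. If $E=1$, draw $X$ from $P'(\cdot|T)$. Data processing gives
$$g\le I(X;D+T|E)\le(1-\delta)I(T;D+T)=(1-\delta)\rho.$$
By Lemma 5, $A_k(r)\le(1-\delta)r$. Finally, $1-\delta\le2k/(b+1)$.

**Lower bound on $C$.** The encoder repeats a bit $x$ over $N=b^4$ channel uses. As an integer,
$$\sum_{i=1}^NT_i=m+\Delta x+\xi,\qquad m=\frac{b^4-b^3}{2}.$$
Here $\xi$ is integer-valued, with mean zero and variance at most $N/4$. Thus $\mathbb E|\xi|\le b^2/2$.

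Write $\sum_iS_i \bmod 2\Delta$ as $\Delta J+V$, with $J\in\{0,1\}$ and $0\le V<\Delta$. The helper sends the single bit $J$. (This is a modulo quantizer in the sense of [15], applied to a sum of states.) The receiver computes
$$\sum_iY_i-\Delta J-m\equiv\Delta x+V+\xi\pmod{2\Delta}.$$
It declares $0$ if the residue lies in $[0,\Delta)$, and $1$ otherwise.

The decision is correct whenever $0\le V+\xi<\Delta$. Since $V$ is uniform and independent of $\xi$, the error probability is at most $\mathbb E|\xi|/\Delta\le1/(2b)$ for either value of $x$.

Successive blocks form a memoryless binary channel. By Fano's inequality its capacity is at least $\ln2-h(1/(2b))$. When $r\le(\ln2)/N$, we can fit $\lfloor nr/\ln2\rfloor$ such blocks into $n$ channel uses. An outer code over these blocks gives the stated lower bound.

**Upper bound on $C$.** The output $Y^n$ is independent of the message, and the helper's index has entropy at most $nr$. Fano's inequality gives $C(r)\le r$. ∎

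## 4. Proof of Theorem 2

The $k$-fold channel is masked, with $G=\mathbb F_2^k$. Given $X=x$, the variable $T$ is uniform on the subgroup $G_x$ of vectors whose support lies within that of $x$.

The law $f_x$ of $D+T$ given $X=x$ is obtained by averaging $f$ over each coset of $G_x$. Since $f_x$ is constant on cosets and gives each the same mass as $f$, we have $H(f_x)-H(f)=\mathrm{KL}(f\|f_x)$. Therefore
$$j=\sum_xp(x)\,\mathrm{KL}(f\|f_x),\qquad \rho=g+j.\tag{5}$$

The function $-\ln(1-\beta)/\beta=\sum_{i\ge1}\beta^{i-1}/i$ is strictly increasing on $(0,1)$. So $c_k$ is strictly decreasing, and
$$-\ln(1-\beta)\ge c_k\beta\qquad(2^{-k}\le\beta<1).\tag{6}$$
Throughout this section, $L=\ln(1/r)$.

### 4.1 Lower bound

Put $\theta=2^{-k}$, and let $f$ be uniform on the nonzero vectors. Let $X$ be the all-one vector with probability $\alpha$, and zero otherwise.

Under the zero input, $D+T$ is uniform on the nonzero vectors. Under the all-one input, it is uniform on $G$. So the indicator of $\{D+T=0\}$ is a sufficient statistic for $X$, and
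$$g=h(\alpha\theta)-\alpha h(\theta)=\alpha\theta\ln(1/\alpha)+O_k(\alpha),$$
$$j=-\alpha\ln(1-\theta)=c_k\alpha\theta.$$

For small $r$, continuity lets us choose a small $\alpha$ with $g+j=kr$. As $r\downarrow 0$, we have $\ln(1/\alpha)\sim L$ and $\alpha\theta\sim kr/L$. Lemma 5 gives
$$A_k(r)\ge\frac gk=r-\frac jk=r-(c_k+o(1))\frac rL.$$

### 4.2 Upper bound

**Lemma 6.** For each $c\in(0,c_k)$ there is $M=M(k,c)$ such that, for all $(p,f)$ and all $\lambda\ge0$,
$$g\le(\lambda/c+M)\,j+2^ke^{-\lambda}.$$

*Proof.* Write $\mathrm{kl}$ for binary relative entropy. As $\eta\downarrow0$, we have $\mathrm{kl}(\eta\beta\|\beta)\to-\ln(1-\beta)$. By (6), we can fix $\eta\in(0,1)$ such that
$$\mathrm{kl}(\eta\beta\|\beta)\ge c\beta\tag{7}$$
for each of the finitely many multiples $\beta$ of $2^{-k}$ in $(0,1)$. We prove the lemma with $M=1/\eta$.

Put $\tau=e^{-\lambda}$. For every law $\nu$ on $G$ we have $g\le\sum_xp(x)\mathrm{KL}(f_x\|\nu)$. Taking $\nu=(f+\tau)/(1+2^k\tau)$ gives
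$$g\le\sum_xp(x)\sum_yf_x(y)\ln\frac{f_x(y)}{f(y)+\tau}+2^k\tau.\tag{8}$$

Fix $x$ and a coset $\Gamma$ of $G_x$ with mass $w=f(\Gamma)>0$. Write $\langle\cdot\rangle$ for the uniform average over $\Gamma$. Put $z(y)=|\Gamma|f(y)/w$, so that $\langle z\rangle=1$. Let $\psi(z)=z\ln z-z+1\ge0$.

The coset contributes $w\langle\psi(z)\rangle$ to $\mathrm{KL}(f\|f_x)$. Its contribution to the inner sum in (8) is
$$w\big\langle-\ln(z+|\Gamma|\tau/w)\big\rangle\le w\big\langle z-1-\ln(z+\tau)\big\rangle.$$
By (5), it suffices to show that
$$\big\langle z-1-\ln(z+\tau)\big\rangle\le(\lambda/c+1/\eta)\langle\psi(z)\rangle.\tag{9}$$

Let $\beta$ be the fraction of points of $\Gamma$ at which $z\le\eta$. At those points, $z-1-\ln(z+\tau)\le\lambda$. At the other points,
$$z-1-\ln(z+\tau)\le z-1-\ln z\le\psi(z)/\eta.$$
The last inequality holds because both sides and their first derivatives vanish at $z=1$, and their second derivatives satisfy $1/z^2\le1/(\eta z)$ on $[\eta,\infty)$. So the left side of (9) is at most $\beta\lambda+\langle\psi(z)\rangle/\eta$.

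It remains to show that $\langle\psi(z)\rangle\ge c\beta$. Suppose $\beta>0$. Then $\beta$ is a multiple of $2^{-k}$, and $\beta<1$ because $\langle z\rangle=1$. The quantity $\langle\psi(z)\rangle$ is the relative entropy of the law $z/|\Gamma|$ with respect to the uniform law on $\Gamma$. The set $\{z\le\eta\}$ has mass at most $\eta\beta$ under the first law and mass $\beta$ under the second. Data processing and (7) give
$$\langle\psi(z)\rangle\ge\mathrm{kl}(\eta\beta\|\beta)\ge c\beta.\qquad∎$$

Now take any random pair with $\mathbb E\rho\le kr$, and put $R=\mathbb Eg/k$. By (5), $\mathbb Ej\le k(r-R)$. Apply Lemma 6 with $\lambda=L+2\ln L$ and take expectations:
$$R\le(\lambda/c+M)(r-R)+2^kr/L^2.$$
Rearranging,
$$r-R\ge\frac{r\,(1-2^k/L^2)}{\lambda/c+M+1}=(c-o(1))\frac rL.$$
This bound does not depend on the random pair. Lemma 5 and the limit $c\uparrow c_k$ give the upper bound on $A_k(r)$. The last assertion of Theorem 2 follows from $c_{k+1}<c_k$ and (2). ∎

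## 5. Proof of Theorem 3

Let $G=\mathbb F_q^5$, with standard basis $e_0,\dots,e_4$. Put
$$v(w)=(1,w,w^2,w^3,w^4),\qquad \mathcal V=\{\sigma e_i:\ \sigma\in\mathbb F_q,\ 1\le i\le4\}.$$
The input is $X=(W,V)\in\mathbb F_q\times\mathcal V$. With $B$ uniform on $\mathbb F_q$, let
$$T=V+B\,v(W).$$
Independently of $B$, the side output $O$ equals $W$ with probability $1/3$ and is an erasure otherwise. We use the resulting masked channel.

### 5.1 The code

Take $W,\sigma_1,\dots,\sigma_4$ independent and uniform on $\mathbb F_q$. Over four channel uses, send $X_i=(W,\sigma_ie_i)$. The helper sends $S_1+\dots+S_4$, which costs $5\ell$ nats. The receiver obtains
$$\Sigma=\sum_{i=1}^4T_i=(0,\sigma_1,\dots,\sigma_4)+\Big(\sum_{i=1}^4B_i\Big)v(W).$$

Given $(W,O^4)$, the vector $\Sigma$ is uniform on $G$. Given $(X^4,O^4)$, it is uniform on a line. Hence
$$I(X^4;O^4,\Sigma)=\big(1-(2/3)^4\big)\ell+4\ell=\tfrac{389}{81}\ell.$$
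An outer code gives $C(5\ell/4)\ge\frac{389}{324}\ell>\frac65\ell$.

### 5.2 Averages along lines

Fix $(p,f)$, and write $p(w)$ for the law of $W$. In this section $\langle\cdot\rangle$ denotes the uniform average over $G$. For $u:G\to\mathbb R$, define
$$(P_wu)(y)=\frac1q\sum_{t\in\mathbb F_q}u(y+t\,v(w)).$$
Put $F=q^5f$ and $F_w=P_wF$. Both have mean $1$.

We use the Fourier argument familiar from finite-field incidence bounds. The operator $P_w$ keeps the Fourier coefficient at $\xi\in\mathbb F_q^5$ if $\xi\cdot v(w)=0$, and sets it to zero otherwise. For $\xi\ne0$, the polynomial $\xi\cdot v(w)$ has at most four roots $w$. Parseval's identity therefore gives
$$\sum_w\big\langle(P_wu-\langle u\rangle)^2\big\rangle\le4\langle u^2\rangle.\tag{10}$$

**Lemma 7.** Let $W$ and $D\sim f$ be independent, and put $n=\lceil5\log_2q\rceil$. For every $\kappa\ge2$,
$$\Pr\Big(F_W(D)>\kappa^2\max\{1,\ p(W)F(D)\}\Big)\le\frac{n+33}{\kappa}.$$

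*Proof.* Partition $G$ into the sets $E_0=\{F\le1\}$ and $E_i=\{2^{i-1}<F\le2^i\}$ for $1\le i\le n$. Put $u_i=F\,\mathbf 1_{E_i}$ and $\mu_i=\langle u_i\rangle$, so that $\sum_i\mu_i=1$. Let $I$ be the index with $D\in E_I$.

If $\phi$ is constant on each line of direction $v(w)$, then
$$\mathbb E[\mathbf 1_{I=i}\,\phi(D)]=\langle u_i\phi\rangle=\langle(P_wu_i)\,\phi\rangle.\tag{11}$$
The event in the lemma is contained in the union of
$$\mathcal B_1=\{F_W(D)>\kappa\,(P_Wu_I)(D)\},$$
$$\mathcal B_2=\big\{(P_Wu_I)(D)>\kappa\max\{1,\ p(W)F(D)\}\big\}.$$

By (11), for each $i$ and each $w$ with $p(w)>0$,
$$\Pr(\mathcal B_1,\ I=i\mid W=w)=\big\langle(P_wu_i)\,\mathbf 1\{F_w>\kappa P_wu_i\}\big\rangle\le\frac{\langle F_w\rangle}{\kappa}=\frac1\kappa.$$
So $\Pr(\mathcal B_1)\le(n+1)/\kappa$.

The event $\mathcal B_2$ cannot occur when $I=0$, because $P_wu_0\le1$. When $I=i\ge1$ and $W=w$, it implies that $D$ lies in the set
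$$\Omega_{i,w}=\big\{P_wu_i>\max\{2,\ \kappa2^{i-1}p(w)\}\big\}.$$
This set is a union of lines of direction $v(w)$. On it we have $P_wu_i\ge2\mu_i$, so
$$P_wu_i\le\frac{(P_wu_i)^2}{\kappa2^{i-1}p(w)}\le\frac{4(P_wu_i-\mu_i)^2}{\kappa2^{i-1}p(w)}.$$
Using (11), then (10), then $u_i\le2^i$, we obtain
$$\Pr(\mathcal B_2,\ I=i)\le\sum_{w:\,p(w)>0}p(w)\big\langle(P_wu_i)\mathbf 1_{\Omega_{i,w}}\big\rangle\le\frac{16\langle u_i^2\rangle}{\kappa2^{i-1}}\le\frac{32\mu_i}{\kappa}.$$
Summing over $i$ gives $\Pr(\mathcal B_2)\le32/\kappa$. ∎

### 5.3 The bound on $A$

For this channel $g_0=H(W)/3$. By (3),
$$5g-3\rho=2g+H(W)-3j.$$
By Lemma 5, it suffices to prove, uniformly in $(p,f)$, that
$$2g+H(W)-3j\le2\ell+O(\ln\ell).\tag{12}$$

Put $Z=D+T$, and let $\chi$ be the indicator that $O$ is not erased. Define the random variables
$$\hat g=\ln\frac{P(Z,O|X)}{P(Z,O)},\quad a=\ln\frac1{p(W)},\quad \hat\jmath=\ln\frac{F(D)}{F_W(D)},\quad d=\ln F_W(D).$$
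Then $\mathbb E\hat g=g$ and $\mathbb Ea=H(W)$. As in (5), $\mathbb E\hat\jmath=j$. So the left side of (12) is the mean of
$$\Phi=2\hat g+a-3\hat\jmath.$$

Write $\zeta\preceq\zeta'$ if $\mathbb Ee^{\zeta-\zeta'}\le4$. Since $t\le e^t$, this implies
$$\mathbb E[\mathbf 1_\Lambda\zeta]\le\mathbb E[\mathbf 1_\Lambda\zeta']+4\qquad\text{for every event }\Lambda.$$
We need four such relations.

1. $a\preceq\ell$, because $\mathbb E[1/p(W)]\le q$.
2. $-\hat\jmath\preceq0$, because $\mathbb E[F_w(D)/F(D)]\le\langle F_w\rangle=1$ for each $w$.
3. $\hat g\preceq a+\ell$, because $e^{\hat g}\le1/p(W,V)$ and $\mathbb E[1/p(V|W)]\le|\mathcal V|\le4q$.
4. $\hat g\preceq\chi a+d$. Indeed, $F_W(Z-V)=F_W(D)$ and $P(O|X)/P(O)=e^{\chi a}$. Hence $e^{\hat g-\chi a-d}=q^{-5}P(O)/P(Z,O)$, which has mean at most $1$.

Put $s=4\ln\ell$, and partition the sample space into
$$\Lambda_1=\{d\le s\},\qquad\Lambda_2=\{d>s,\ \hat\jmath\ge a-s\},\qquad\Lambda_3=\{d>s,\ \hat\jmath<a-s\}.$$
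Lemma 7 with $\kappa=\ell^2$ gives $\Pr(\Lambda_3)=O(1/\ell)$. These events and the variable $a$ depend only on $(W,D)$, which is independent of $\chi$.

On $\Lambda_1$, use relations 4, 2 and 1, together with $\mathbb E\chi=1/3$:
$$\mathbb E[\mathbf 1_{\Lambda_1}\Phi]\le\tfrac53\mathbb E[\mathbf 1_{\Lambda_1}a]+2s+O(1)\le\tfrac53\ell\Pr(\Lambda_1)+2s+O(1).$$
On $\Lambda_2$, use relation 3 and $\hat\jmath\ge a-s$. The terms in $a$ cancel:
$$\mathbb E[\mathbf 1_{\Lambda_2}\Phi]\le2\ell\Pr(\Lambda_2)+3s+O(1).$$
On $\Lambda_3$, use relations 3, 2 and 1:
$$\mathbb E[\mathbf 1_{\Lambda_3}\Phi]\le5\ell\Pr(\Lambda_3)+O(1)=O(1).$$
Adding the three bounds proves (12). ∎

## 6. Proof of Theorem 4

From a masked channel we build two networks. In both, $X_1$ is the input to $K$ and $X_2\in G$.

- The **interference channel** has outputs $Y_1=(X_2+T,O)$ and $Y_2=X_2$.
- The **MAC** has output $\tilde Y=(Y,X_2)$, where $Y=(S+T,O)$. Encoder 2 observes $S$ strictly causally. The state of Encoder 1 is constant.

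**Proposition 8.** Let $0<r<\ln|G|$. In both networks:

1. $(C(r),\ \ln|G|-r)\in\mathcal C$.
2. If $(R_1,\ \ln|G|-r)\in\mathcal I_k$, then $R_1\le A_k(r)$.

*Proof of 1.* Take a length-$n$ code for the masked channel with error probability $\epsilon$. Its helper partitions $G^n$ into $M\le e^{nr}$ bins.

Bins of size less than $|G|^n/(2M)$ have total probability at most $1/2$. So some bin of size at least $|G|^n/(2M)$ has conditional error probability at most $2\epsilon$. In the interference channel, let this bin be the codebook of User 2. Receiver 1 runs the original decoder with this bin's index, and Receiver 2 makes no errors.

For the MAC, use block-Markov forwarding of the bin index, as in [12, 13]. Encoder 1 uses the code in each block. Encoder 2 uses its noiseless input to send the bin index of the previous block's states, together with one of $\lfloor|G|^n/M\rfloor$ fresh messages. One extra block delivers the last index. Let $n\to\infty$, and then let the number of blocks grow.

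In both cases, letting the code rate tend to $C(r)$ proves the claim.

*Proof of 2.* The $k$-fold network is the network built from the $k$-fold masked channel, so we may take $k=1$. We first show that each inner bound implies
$$R_1\le I(X;Y|U,Q),\qquad R_1+R_2\le I(X,U;Y|Q)+H(S|U,Q)\tag{13}$$
for some law $P_QP_{X|Q}P_{SU|Q}$. Here $S$ need not be uniform.

The Han–Kobayashi region, in the form stated in [7, Theorem 1], is a union over laws $P_QP_{U_1X_1|Q}P_{U_2X_2|Q}$. Its constraints include
$$\begin{aligned}R_1&\le I(X_1;Y_1|U_2,Q),\\ R_1+R_2&\le I(X_1,U_2;Y_1|Q)+I(X_2;Y_2|U_1,U_2,Q).\end{aligned}$$
These are (13) with $(X,S,U)=(X_1,X_2,U_2)$.

The Li–Simeone–Yener region [11, Theorem 2] is the convex hull of a union over laws $\prod_{i=1}^2P_{X_i}P_{S_i}P_{V_i|X_iS_i}$. Its constraints include
$$\begin{aligned}R_1&\le I(X_1,V_1;\tilde Y|X_2,V_2)-I(V_1;S_1|X_1),\\
R_1+R_2&\le I(X_1,X_2,V_1,V_2;\tilde Y)-I(V_1;S_1|X_1)-I(V_2;S_2|X_2).\end{aligned}$$
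Since $S_1$ is constant, $V_1$ is independent of everything else given $X_1$, and it drops out. Put $(X,U,Q)=(X_1,V_2,X_2)$. The first constraint becomes the first inequality in (13). The right side of the second becomes
$$H(X_2)-\ln|G|+I(X,U;Y|Q)+H(S|U,Q),$$
and $H(X_2)\le\ln|G|$. Convex combinations are absorbed into $Q$. So (13) holds in this case too.

Now define a random pair $(p,f)$ as in the proof of Lemma 5. Identity (4) did not use uniformity of $S$. The chain rule gives
$$I(X,U;Y|Q)+H(S|U,Q)=\mathbb Eg_0+H(S+T|O,Q)-\mathbb Ej.$$
With $R_2=\ln|G|-r$, the inequalities (13) therefore imply
$$R_1\le\mathbb Eg,\qquad R_1\le r+\mathbb Eg_0-\mathbb Ej.$$

If $\mathbb E\rho\le r$, Lemma 5 gives $R_1\le A(r)$.

Otherwise put $t=r/\mathbb E\rho<1$. Independently, with probability $1-t$, replace $f$ by the uniform law, for which $g=g_0$ and $\rho=0$. The new random pair has mean helper rate $r$. By Lemma 5 and (3),
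$$A(r)\ge\mathbb Eg_0+t\,(\mathbb Eg-\mathbb Eg_0)=\mathbb Eg_0+r-t\,\mathbb Ej\ge R_1.$$
Continuity of $A$ extends the conclusion to the closure of each region. ∎

Theorem 4 now follows from Proposition 8.

For (a), use the channel of Theorem 1 with $b$ large and $r=(\ln 2)/b^4$.

For (b), use the channel of Theorem 2. The interference channel obtained has $Y_2=X_2$, and $Y_1$ equals $X_2$ if $X_1=0$ and is a fair coin if $X_1=1$.

For (c), use the channel of Theorem 3, for which $(\frac65\ell,\frac{15}4\ell)\in\mathcal C$. If subtracting $\gamma$ from both coordinates gives a point of $\mathcal I_1$, then
$$\tfrac65\ell-\gamma\le\tfrac25\ell+\tfrac35\big(\tfrac54\ell+\gamma\big)+O(\ln\ell).$$
This forces $\gamma\ge\ell/32-O(\ln\ell)$, which fails for large $q$. ∎

## 7. Scope

These results settle the conjecture, but they do not determine $C(r)$ in general. Theorems 2 and 4(b) exclude every finite-letter extension of the stated bounds; they do not exclude a different computable formula. In Theorem 2, the range of $r$ on which we prove $A_k(r)<C(r)$ depends on $k$. The unbounded additive gaps are proved for $k=1$.
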